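\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\A}{\mathcal A}
\newcommand{\jr}{\langle r\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Time-periodic black holes and superradiant instability in Anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the search for time-periodic solutions of the Einstein equations with a negative cosmological constant, we study the vacuum equations in $4+1$ dimensions, with the Einstein cylinder $\R\times\Sp$ as conformal boundary.

We first construct black holes of arbitrarily small mass which are periodic in time and are not stationary. They form two-parameter families, one for each member of a sequence of linear modes of Anti-de Sitter space, and no Diophantine condition is needed. Their angular momentum can far exceed the extremality bound of the stationary Myers--Perry family.

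We then prove the superradiant instability at the non-linear level. If an explicit quadratic form attached to an equal-spin Myers--Perry black hole takes a negative value, then an exact vacuum solution converges to this black hole in the infinite past and leaves it at an exponential rate. For every $\Omega_0>3/2$, this applies to all sufficiently small subextremal black holes with angular velocity at least $\Omega_0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Stability/instability of the Anti-de Sitter spacetime and its black holes}
We consider the Einstein vacuum equations in $4+1$ dimensions,
\begin{equation}\label{eve}
\mathrm{Ric}(g)=-4g .
\end{equation}
The conformal boundary of the Anti-de Sitter solution (AdS) is the Einstein cylinder, and we prescribe this boundary throughout. It reflects radiation, so that small waves keep interacting forever. Bizo\'n--Rostworowski \cite{BR} gave numerical evidence that such waves typically collapse, and Moschidis \cite{Mos} proved collapse for massless Vlasov matter. Maliborski--Rostworowski \cite{MR} found, formally and numerically, exceptional solutions which are periodic in time. As a step towards the Einstein equations, Chatzikaleas--Smulevici \cite{CS1} constructed periodic solutions of two semi-linear models, bifurcating from single modes, with frequencies in a Cantor-like set.

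Reflection also affects black holes. A wave scattered by a rotating black hole may come back with more energy than it had. Hawking--Reall \cite{HR} observed that this superradiant amplification can repeat when the angular velocity of the horizon exceeds $1$. The black hole should then be unstable.

\subsection{The black resonators of Dias--Santos--Way and Ishii--Murata}
Kunduri--Lucietti--Reall \cite{KLR} proposed that less symmetric black holes branch off at the threshold of this instability. These \emph{black resonators} were found numerically by Dias--Santos--Way \cite{DSW} in $3+1$ dimensions and by Ishii--Murata \cite{IM} in $4+1$ dimensions. A resonator is a black hole surrounded by a rigidly rotating gravitational wave. It is periodic but not stationary, a behaviour which is excluded near infinity in asymptotically flat vacuum spacetimes \cite{AS}.

To our knowledge, neither the existence of resonators nor the non-linear superradiant instability had been proved for the vacuum equations, in any dimension. We prove both for \eqref{eve}.

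\subsection{The ansatz and the Myers--Perry family}
Let $\sigma_1,\sigma_2,\sigma_3$ be left-invariant forms on $\Sp=SU(2)$, orthonormal for the unit round metric, with $d\sigma_1=2\sigma_2\wedge\sigma_3$ and cyclically. Set $\sigma_+=\sigma_1+i\sigma_2$, and let $Z$ be the Hopf field, dual to $\sigma_3$. We use the symmetry class of \cite{IM}:
\begin{equation}\label{ansatz}
g=h+r^2e^{2w}\,\frac{|\sigma_++\psi\overline{\sigma_+}|^2}{1-|\psi|^2}+r^2e^{-4w}(\sigma_3+\A)^2 .
\end{equation}
Here $h$ is a Lorentzian metric on a surface and $\A$ is a one-form on this surface. The functions $r>0$, $w\in\R$ and $\psi\in\mathbb C$, $|\psi|<1$, are also defined on it. These are the metrics invariant under the compact group $\mathcal G$ generated by $SU(2)$ and by the flow of $Z$ through the angle $\pi/2$. The orbits have volume $2\pi^2r^3$. Flowing along $Z$ by a function $\chi$ on the surface acts by
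\begin{equation}\label{gauge}
(\A,\psi)\longmapsto(\A+d\chi,\ e^{-4i\chi}\psi).
\end{equation}
We call the frame \emph{non-rotating} if $\A\to0$ at infinity.

Define $Q$ by writing $d\A$ as $Qe^{4w}r^{-5}$ times the area form of $h$. Our solutions satisfy $Q\to Q_\infty$ and $|\nabla r|^2=1+r^2-\mu r^{-2}+o(r^{-2})$ as $r\to\infty$. We set
\[
E=\frac{3\pi}{8}\mu,\qquad J=\frac\pi8Q_\infty,\qquad \Pi=\lim_{r\to\infty}r^4(w,\psi).
\]
These are the mass, the angular momentum and, up to a constant factor, the anisotropic part of the boundary stress tensor.

The Myers--Perry--AdS black holes with equal spins \cite{HHT,KLR} have $\psi=0$. With $q=\alpha\rho^{-4}$ and $G=(1+\rho^2)(1+q)-m\rho^{-2}$, they are given by
\begin{equation}\label{MP}
\begin{gathered}
h=-\frac{G}{1+q}dt^2+\frac{d\rho^2}{G},\qquad r=\rho(1+q)^{1/6},\qquad e^{-6w}=1+q,\\
\A=\Phi_*dt,\qquad \Phi_*=\Omega-\frac{\sqrt{m\alpha}}{\rho^4+\alpha}.
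\end{gathered}
\end{equation}
The subextremal ones are parametrized by the horizon radius $\rho_+>0$ and by $q_+\in[0,1+2\rho_+^2)$, through
\[
\alpha=q_+\rho_+^4,\qquad m=\rho_+^2(1+\rho_+^2)(1+q_+),\qquad \Omega^2=\frac{q_+(1+\rho_+^2)}{\rho_+^2(1+q_+)} .
\]
The number $\Omega\ge0$ is the angular velocity of the horizon, and $\Phi_*(\rho_+)=0$. One has $E=\frac\pi8(3m+\alpha)$ and $J=\frac\pi2\sqrt{m\alpha}$. Since $\alpha<m$, the pair $(E,J)$ determines the solution. Since $\alpha\le m^2$, the whole family obeys
\begin{equation}\label{extremal}
J\lesssim E^{3/2}.
\end{equation}

\subsection{Main results and general strategy}
Write $\jr=(1+r^2)^{1/2}$. In the non-rotating frame, the equation for $\psi$ linearized at AdS has the modes $e^{4i\Omega_nt}e_n(r)$, $n\geq0$, where
\begin{equation}\label{modes}
\Omega_n=\frac{n+3}{2},\qquad e_n=c_n\frac{r^2}{\jr^{6}}P_n^{(3,2)}\Big(\frac{1-r^2}{1+r^2}\Big),\qquad \int_0^\infty e_n^2\,\frac{r^3dr}{\jr^{2}}=1,
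\end{equation}
and $P_n^{(3,2)}$ is a Jacobi polynomial.

\begin{theorem}[Main result 1: Existence of time-periodic vacuum black holes]\label{T1}
Let $n\ge0$. There exist $\epsilon_0>0$ and, for $0<r_+\le\epsilon_0$ and $|\epsilon|\le\epsilon_0$, a smooth solution $g$ of \eqref{eve} of the form \eqref{ansatz} on $\R\times(r_+,\infty)\times\Sp$. With $\delta=r_++|\epsilon|$, it has the following properties.
\begin{enumerate}
\item The metric $r^{-2}g$ extends smoothly to $r=\infty$, where it induces the Einstein cylinder. The metric $g$ extends smoothly to a non-degenerate bifurcate Killing horizon at $r=r_+$.
\item In the non-rotating frame, $g$ has period $\pi/(2\Omega)$ in $t$, and
\[
\Omega=\Omega_n+O(\delta),\qquad \psi=\tfrac12\epsilon\, e^{4i\Omega t}\big(e_n+O(\delta)\big).
\]
\item If $\epsilon\neq0$, no Killing field of $g$ is timelike on a neighbourhood $\{r>R\}$ of infinity. If $\epsilon=0$, then $g$ is a Myers--Perry solution.
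\item The charges are continuous in $(r_+,\epsilon)$, and
\[
E=\frac{3\pi}{8}r_+^2+2\pi\Omega_n^2\epsilon^2+O(\delta^3),\qquad J=2\pi\Omega_n\epsilon^2+O(\delta^3).
\]
\end{enumerate}
\end{theorem}

\begin{cor}[Black holes beyond extremality]\label{C1}
Let $n\geq0$ and $0<j<2/(n+3)$. For every sufficiently small $E>0$, the $n$-th family contains a non-stationary black hole of mass $E$ and angular momentum $J=jE$.
\end{cor}

By \eqref{extremal}, no solution \eqref{MP} has these charges. Taking $j$ small, we also obtain arbitrarily many black holes with the same charges and different angular velocities.

For the second result, we attach to \eqref{MP} the quadratic form
\begin{equation}\label{form}
\mathfrak q(f)=\int_{\rho_+}^\infty\Big(Gf_\rho^2+\frac{8}{\rho^2}\,\frac{1-q}{1+q}f^2-\frac{16(1+q)\Phi_*^2}{G}f^2\Big)\rho^3d\rho,\qquad f\in C_c^\infty(\rho_+,\infty).
\end{equation}

\begin{theorem}[Main result 2: Non-linear superradiant instability]\label{T2}
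Let $g_*$ be a subextremal solution \eqref{MP} for which $\mathfrak q$ takes a negative value. Write it in ingoing coordinates $(v,r)$, with horizon at $r=r_+$. There exist $\lambda,c>0$, $r_1<r_+$ and a smooth solution $g$ of \eqref{eve} of the form \eqref{ansatz} on $(-\infty,0]\times[r_1,\infty)\times\Sp$ with the following properties.
\begin{enumerate}
\item It has the same conformal boundary and the same charges $(E,J)$ as $g_*$. The inner boundary $\{r=r_1\}$ is spacelike.
\item In the coordinates $(v,1/r)$, the tensor $r^{-2}(g-g_*)$ is smooth up to $r=\infty$, and each of its derivatives is $O(e^{\lambda v})$.
\item $|\Pi(v)-\Pi_*|\ge c\,e^{\lambda v}$ for all $v\le0$, where $\Pi_*$ is the value of $\Pi$ for $g_*$.
\end{enumerate}
For every $\Omega_0>3/2$ there is $\rho_0>0$ such that the hypothesis holds for all subextremal solutions with $\rho_+\le\rho_0$ and $\Omega\ge\Omega_0$.
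\end{theorem}

The data induced by $g$ on earlier and earlier slices therefore converge in $C^\infty$ to those of $g_*$, while their evolutions all reach a fixed distance from $g_*$. The distance is seen in the boundary stress tensor, so it is not a gauge effect. It is not a drift along the Myers--Perry family either, because the charges are those of $g_*$.

The resonators are independent of $t$ in a rotating frame, so Theorem \ref{T1} is a problem about ordinary differential equations. As in the scheme of Bambusi--Paleari \cite{BP} used in \cite{CS1}, we start from a single mode and prove that it is non-degenerate. The difficulty is that the limit $r_+\to0$ is singular. An explicit barrier gives estimates which are uniform in $r_+$, and this uniformity is what yields Corollary \ref{C1}.

For Theorem \ref{T2}, we first find a growing mode by a continuation argument. We then solve the time-dependent equations by a convergent power series in $z=e^{\lambda v}$, in the manner of the parametrization method for invariant manifolds \cite{CFL}. The $n$-th coefficient solves an elliptic equation with the large parameter $n\lambda$. This equation degenerates at the horizon, where the quasi-linear terms would lose a derivative. We avoid the loss by working with functions which are holomorphic in a complex disc around $r_+$. The equation does not degenerate on the boundary circle, and the maximum modulus principle recovers the missing derivative inside.

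\subsection{Remarks}
\noindent(Small divisors) The families of Theorem \ref{T1} have no gaps, unlike those of \cite{CS1}. Their time dependence is a rigid rotation, so no small divisors arise.

\smallskip\noindent(Scope) Both proofs use the symmetry of $\Sp$, and we do not treat $3+1$ dimensions. Instability is expected for all $\Omega>1$, but the modes responsible for small black holes with $\Omega<3/2$ lie outside the class \eqref{ansatz}. A solution with symmetry does of course prove instability among all perturbations.

\smallskip\noindent(Late times) We do not determine the future of the solutions of Theorem \ref{T2}, and we do not claim that the resonators are stable. Numerically they are unstable to less symmetric perturbations \cite{IMSW}.

\subsection{Previous works}
Green--Hollands--Ishibashi--Wald \cite{GHIW} showed that AdS black holes with an ergoregion have linear perturbations of negative canonical energy. Their argument gives neither a growth rate nor a non-linear statement. Growing gravitational modes of \eqref{MP} were computed numerically by Murata \cite{Mur}. The non-linear instability of Kerr--AdS was simulated by Chesler--Lowe \cite{CL}.

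For the Klein--Gordon equation, growing modes were constructed by Shlapentokh-Rothman \cite{SR} on Kerr and by Dold \cite{Dold} on Kerr--AdS. Proposition \ref{growing} uses their idea of pushing a real mode into the unstable half-plane. Chodosh--Shlapentokh-Rothman \cite{CSR} constructed black holes carrying a time-periodic scalar field; their metrics are stationary. The picture of a small black hole at the centre of a linear mode, with additive charges, comes from the formal work \cite{Basu,DHS}.

Chru\'sciel \cite{Chr} obtained periodic vacuum solutions driven by time-dependent boundary data. Periodic solutions of semi-linear equations on AdS are studied further in \cite{CS2}. Kehle--Moschidis \cite{KM} recently proved norm inflation for a quasi-linear model equation on Schwarzschild--AdS.

\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{S2} derives the reduced equations and analyses them at infinity.
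\item Section \ref{S3} proves the non-degeneracy of the modes \eqref{modes} and finds a growing mode of \eqref{MP}.
\item Section \ref{S4} proves Theorem \ref{T1} and Corollary \ref{C1}.
\item Section \ref{S5} proves Theorem \ref{T2}.
\end{itemize}

\subsection{Notation}
A prime denotes $\partial_r$. Indices $A,B$ and the connection $\nabla$ refer to $h$, and $D=\nabla+4i\A$. A subscript $*$ marks the Myers--Perry background. Implicit constants may depend on $n$ in Sections \ref{S31} and \ref{S4}, but not on $r_+$ or $\epsilon$. In Sections \ref{S32} and \ref{S5} they may depend on $g_*$.

\section{The reduced equations}\label{S2}

\subsection{The reduced action}
Write $|\psi|=\tanh(u/2)$ and set
\begin{gather*}
U=8e^{-2w}\cosh u-2e^{-8w}-8e^{4w}\sinh^2u,\\
T_{AB}=6\nabla_Aw\nabla_Bw+\frac{2\Re(D_A\psi\overline{D_B\psi})}{(1-|\psi|^2)^2}.
\end{gather*}
The function $U$ is analytic in $(w,\Re\psi,\Im\psi)$, and $U=6-48w^2-4u^2$ up to cubic terms.

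\begin{lemma}[Reduced action]
The metric \eqref{ansatz} solves \eqref{eve} if and only if $(h,r,\A,w,\psi)$ is a critical point of
\begin{equation}\label{action}
\int r^3\Big(R_h+\frac{6|\nabla r|^2}{r^2}+12+\frac{U}{r^2}-\frac{r^2e^{-4w}}4F_{AB}F^{AB}-T^A{}_A\Big)d\mu_h,\qquad F=d\A .
\end{equation}
\end{lemma}
\begin{proof}
Since $\mathcal G$ is compact, we may restrict the action $\int(R_g+12)\,d\mu_g$ to invariant metrics \cite{Pal}. An orbit has the principal radii $re^{w\pm u/2}$ and $re^{-2w}$, so its scalar curvature is $U/r^2$. Its second fundamental form $\mathrm{II}$ satisfies
\[
|\mathrm{II}|^2=3|\nabla\log r|^2+T^A{}_A,\qquad |\operatorname{tr}\mathrm{II}|^2=9|\nabla\log r|^2 .
\]
By O'Neill's formulas \cite[Chapter 9]{Besse}, $r^3R_g$ differs by a divergence from
\[
r^3\big(R_h+Ur^{-2}-\tfrac14r^2e^{-4w}F_{AB}F^{AB}+|\operatorname{tr}\mathrm{II}|^2-|\mathrm{II}|^2\big).\qedhere
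\]
\end{proof}

Varying $h$, $w$ and $\psi$ gives
\begin{gather}
3r^2\nabla_A\nabla_Br+r^3T_{AB}\ \text{ is a multiple of } h_{AB},\label{tf}\\
\Box_h r^3=12r^3+rU-\tfrac12Q^2e^{4w}r^{-5},\label{tr}\\
r^{-3}\nabla^A(r^3\nabla_Aw)=-\tfrac1{12}r^{-2}U_w+\tfrac16Q^2e^{4w}r^{-8},\label{weq}\\
r^{-3}D^A(r^3D_A\psi)+\frac{2\bar\psi\,D^A\psi D_A\psi}{1-|\psi|^2}=-\frac{(1-|\psi|^2)^2}{2r^2}\,U_{\bar\psi}.\label{psieq}
\end{gather}
There remain the equations obtained by varying $\A$ and $r$.

\subsection{The ingoing gauge}
Let $h=-Ne^kdv^2+2e^kdv\,dr$ and $\A=\Phi\,dv$. Set
\[
\mathcal Bf=2f_v'+3r^{-1}f_v+r^{-3}(r^3Nf')' .
\]
The $rr$ component of \eqref{tf}, equation \eqref{tr}, the variation of $\Phi$ and the definition of $Q$ give
\begin{equation}\label{hyp}
\begin{aligned}
k'&=\frac r3\Big(6w'^2+\frac{2|\psi'|^2}{(1-|\psi|^2)^2}\Big),&
Q'&=\frac{16r^3\Im(\psi\bar\psi')}{(1-|\psi|^2)^2},\\
(3r^2N)'&=e^k\big(12r^3+rU-\tfrac12Q^2e^{4w}r^{-5}\big),\quad&
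\Phi'&=e^{k+4w}Qr^{-5}.
\end{aligned}
\end{equation}
Equations \eqref{weq} and \eqref{psieq} become
\begin{equation}\label{wave}
\begin{aligned}
\mathcal Bw&=e^k\big(-\tfrac1{12}r^{-2}U_w+\tfrac16Q^2e^{4w}r^{-8}\big),\\
\mathcal B\psi&=-4i\big(2\Phi\psi'+\Phi'\psi+3r^{-1}\Phi\psi\big)
-\frac{2\bar\psi\,(2\psi'D_v\psi+N\psi'^2)}{1-|\psi|^2}
-e^k\frac{(1-|\psi|^2)^2}{2r^2}U_{\bar\psi}.
\end{aligned}
\end{equation}
The other equations follow from these, by an argument going back to \cite{BBM}.

\begin{lemma}[Supplementary equations and regularity at infinity]\label{infinity}
Consider a smooth solution of \eqref{hyp}--\eqref{wave} for $v$ in an interval and $r\ge r_1$. Suppose that $f=(w,\psi)$, $rf'$ and all their $v$-derivatives are $O(r^{-3})$. Suppose also that, as $r\to\infty$,
\begin{equation}\label{bc}
k\to0,\qquad Q\to Q_\infty,\qquad\Phi\to\Phi_\infty,\qquad r^2(N-1-r^2)\to-\mu,
\end{equation}
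where the limits do not depend on $v$. Then $g$ solves \eqref{eve}. Moreover $r^4f$ and $r^{-2}g$ are smooth in $(v,1/r)$ up to $r=\infty$, and the conformal boundary is the Einstein cylinder.
\end{lemma}
\begin{proof}
We integrate \eqref{hyp} from infinity. This shows that $k=O(r^{-6})$ and that the other limits in \eqref{bc} are attained at the rate $O(r^{-2})$. The same bounds hold for $v$-derivatives.

Let $\mathcal E_{AB}$, $\mathcal M^A$ and $\mathcal D$ be the variational derivatives of \eqref{action} with respect to $h$, $\A$ and $r$. Invariance under \eqref{gauge}, together with \eqref{psieq}, gives $\nabla_A\mathcal M^A=0$. Since $\mathcal M^v=0$, the function $e^k\mathcal M^r$ is independent of $r$. It equals $\pm Q_v$ up to terms bounded by $r^3|\psi|(|D_v\psi|+N|\psi'|)=O(r^{-2})$. Hence it vanishes.

Invariance under diffeomorphisms now shows that $\nabla^A\mathcal E_{AB}$ is a non-zero constant multiple of $\mathcal D\nabla_Br$. The trace and the $rr$ component of $\mathcal E_{AB}$ vanish, so $\mathcal E_{AB}=\mathcal E\,\nabla_Av\nabla_Bv$. Its divergence is $e^{-k}\mathcal E'\nabla_Bv$. Therefore $\mathcal D=0$ and $\mathcal E'=0$. Contracting \eqref{tf} twice with the null vector $\partial_v+\frac12N\partial_r$, we find that $\mathcal E$ is a constant multiple of
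\[
\tfrac32r^2e^k(Ne^{-k})_v+r^3(T_{vv}+NT_{vr})=O(r^{-2}).
\]
Thus $\mathcal E=0$, and $g$ solves \eqref{eve}.

Set $P=r^3Nf'$. By \eqref{wave}, $P'=O(r^{-1})$, so $f$ and $rf'$ are $O(r^{-4}\log r)$. Using \eqref{wave} again gives $P'=O(r^{-2}\log r)$, so $P$ has a limit. The same holds for $v$-derivatives. In the variable $x=1/r$ we have
\[
(r^4f)(x)=-\int_0^1\tau^3\,\frac{P}{x^2N}\Big|_{\tau x}\,d\tau .
\]
By \eqref{wave}, $\partial_xP$ is a smooth function of $x$, $r^4f$, $P$, $k$, $Q$, $\Phi$, $x^2N$ and their first $v$-derivatives. Suppose that $P$, $r^4f$ and all their $v$-derivatives are $C^j$ up to $x=0$. By \eqref{hyp}, so are $x^{-8}k$, $Q$, $\Phi$ and $x^2N$. Then $P$ is $C^{j+1}$, and so are $x^2N$ and $r^4f$. Smoothness follows by induction.

The boundary metric is $-dv^2+|\sigma_+|^2+(\sigma_3+\Phi_\infty dv)^2$. It becomes the standard one after \eqref{gauge} with $\chi=-\Phi_\infty v$.
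\end{proof}

\subsection{The co-rotating gauge}
Let $h=e^k(-Ndt^2+N^{-1}dr^2)$, $\A=\Phi\,dt$ and $\psi=\tanh(u/2)$, where all functions are real and depend only on $r$. The equations read
\begin{align}
k'&=\tfrac r3\big(6w'^2+\tfrac12u'^2+8N^{-2}\Phi^2\sinh^2u\big),\label{s1}\\
Q'&=16r^3N^{-1}\Phi\sinh^2u,\qquad \Phi'=e^{k+4w}Qr^{-5},\label{s2}\\
(3r^2N)'&=e^k\big(12r^3+rU-\tfrac12Q^2e^{4w}r^{-5}\big),\label{s3}\\
r^{-3}(r^3Nw')'&=e^k\big(-\tfrac1{12}r^{-2}U_w+\tfrac16Q^2e^{4w}r^{-8}\big),\label{s4}\\
r^{-3}(r^3Nu')'&=-e^kr^{-2}U_u-8N^{-1}\Phi^2\sinh2u .\label{s5}
\end{align}
A solution becomes a solution of \eqref{hyp}--\eqref{wave} if we set $v=t+y(r)$ and apply \eqref{gauge} with a function $\chi(r)$, where
\begin{equation}\label{change}
y'=1/N,\qquad\chi'=\Phi/N .
\end{equation}

\section{The linear eigenvalue problems}\label{S3}

\subsection{Non-degeneracy of the 1-modes}\label{S31}
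For small $r_+>0$, we define on $[r_+,\infty)$
\[
N_0=1+r^2-\frac{r_+^2(1+r_+^2)}{r^2},\qquad\phi_0=1-\frac{r_+^4}{r^4},\qquad V_0=\frac{\phi_0^2}{N_0},
\]
and $Lf=r^{-3}(r^3N_0f')'-8r^{-2}f$. Note that
\[
\phi_0\simeq1-r_+/r,\qquad N_0\simeq\phi_0\jr^2,\qquad V_0=\jr^{-2}\big(1+O(r_+^2r^{-2})\big).
\]
With $\varpi=r\jr^{-4}$, let $X\subset C^1[r_+,\infty)$ and $Y\subset C^0[r_+,\infty)$ be the spaces with norms
\[
\|f\|_X=\sup\frac{|f|+r|f'|}{\varpi},\qquad\|F\|_Y=\sup\frac{r^2|F|}{\jr^2\varpi}.
\]

\begin{lemma}[Uniform inverse]\label{inverse}
For small $r_+$ and $F\in Y$, the equation $Lf=F$ has a unique solution $f\in X$, and $\|f\|_X\lesssim\|F\|_Y$.
\end{lemma}
\begin{proof}
The homogeneous equation has a positive increasing solution which is regular at $r_+$. It also has a positive decreasing solution which is $O(r^{-4})$. The associated Green function gives the unique solution in $C^1[r_+,\infty)$ which tends to zero, and shows that $-L^{-1}$ preserves positivity. We compute
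\[
-L\varpi=\big(5r^{-2}+3+16\jr^{-2}\big)\varpi+r_+^2(1+r_+^2)r^{-3}(r\varpi')' .
\]
The last term is positive for $r$ below an absolute constant, and it is $O(r_+^2\varpi)$ above this constant. Hence $-L\varpi\ge r^{-2}\jr^2\varpi$, which gives $|f|\le\|F\|_Y\varpi$. Integrating the equation from $r_+$, we obtain
\[
|r^3N_0f'|\lesssim\|F\|_Y(r-r_+)r^2\jr^{-2}.
\]
Thus $|f'|\lesssim\|F\|_Y\jr^{-4}$.
\end{proof}

Set $(f|e_n)=\int_{r_+}^\infty fe_nr^3\jr^{-2}dr$.

\begin{lemma}[Non-degeneracy]\label{nondeg}
For small $r_+$ and $F\in Y$, there is a unique pair $(f,\tau)\in X\times\R$ such that
\begin{equation}\label{border}
Lf+16\Omega_n^2V_0f+\tau V_0e_n=F,\qquad(f|e_n)=0 .
\end{equation}
It satisfies $\|f\|_X+|\tau|\lesssim\|F\|_Y$. Moreover $\|Le_n+16\Omega_n^2V_0e_n\|_Y\lesssim r_+$.
\end{lemma}
\begin{proof}
The function $e_n$ solves
\begin{equation}\label{ads}
r^{-3}(r^3\jr^2e_n')'-8r^{-2}e_n+16\Omega_n^2\jr^{-2}e_n=0
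\end{equation}
and is $O(r^2)$ at the origin. This gives the last assertion.

Multiplication by $V_0$ is compact from $X$ to $Y$, so \eqref{border} has index zero. It suffices to prove the estimate. If it fails, there are $r_+\to0$ and solutions with $\|f\|_X+|\tau|=1$ and $\|F\|_Y\to0$. A subsequence converges locally uniformly on $(0,\infty)$. The limit satisfies $|f|+r|f'|\le\varpi$ and solves \eqref{ads} with the right-hand side $-\tau\jr^{-2}e_n$. Testing against $r^3e_n$ gives $\tau=0$. The second solution of \eqref{ads} behaves like $r^{-4}$ at the origin, so the limit is a multiple of $e_n$. By orthogonality it is zero.

Now $r^2\jr^{-2}V_0\lesssim r^2\jr^{-4}$, which tends to zero at both ends of $(0,\infty)$. Hence $\|V_0f\|_Y\to0$ along the subsequence. Lemma \ref{inverse} gives $\|f\|_X\to0$, a contradiction.
\end{proof}

\subsection{A growing mode}\label{S32}
Write \eqref{MP} in the co-rotating gauge, with $y'=1/N_*$. Linearizing \eqref{psieq} and inserting $\psi=e^{st}f(r)$ gives the case $\theta=1$ of
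\begin{equation}\label{radial}
\begin{gathered}
r^{-3}(r^3N_*f')'=\Big(\frac{(s+4i\theta\Phi_*)^2}{N_*}+V_\theta\Big)f,\\
V_\theta=\frac{e^{k_*}(16e^{4w_*}-8e^{-2w_*})+C(1-\theta)}{r^2}.
\end{gathered}
\end{equation}
We let $\theta\in[0,1]$, and fix $C>0$ so large that $V_\theta>0$ at $\theta=0$. Since $e^{k_*}r^3dr=\rho^3d\rho$, the form \eqref{form} is the case $\theta=1$ of
\[
\mathfrak q_\theta(f)=\int\big(N_*f'^2+V_\theta f^2-16\theta^2N_*^{-1}\Phi_*^2f^2\big)r^3dr .
\]

\begin{prop}[Existence of a growing mode]\label{growing}
Suppose that $\mathfrak q$ takes a negative value. Then, for $\theta=1$ and some $s$ with $\Re s>0$, equation \eqref{radial} has a solution $f\neq0$ such that $f=O(r^{-4})$ and $e^{-sy}f$ is analytic at $r_+$.
\end{prop}
\begin{proof}
Both $r_+$ and $\infty$ are regular singular points. Let $f_H=e^{sy}(1+O(r-r_+))$ and $f_\infty=r^{-4}(1+O(r^{-1}))$ be the Frobenius solutions. Their Wronskian
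\[
\mathcal W(s,\theta)=r^3N_*(f_H'f_\infty-f_Hf_\infty')
\]
is analytic in $\theta$, and holomorphic in $s$ near $\{\Re s\ge0\}$. We follow its zeros as $\theta$ increases.

\emph{The zeros with $\Re s>0$ are bounded.} At such a zero, $f=f_H$ satisfies
\[
\int\Big(N_*|f'|^2+V_\theta|f|^2+\frac{(s+4i\theta\Phi_*)^2}{N_*}|f|^2\Big)r^3dr=0 .
\]
Since $0\le\Phi_*\le\Omega$, the imaginary part gives $-4\Omega\le\Im s\le0$. The real part then gives $(\Re s)^2\le16\Omega^2+\sup|N_*V_\theta|$.

\emph{The only possible imaginary zero is $s=0$.} For imaginary $s$, the coefficients are real, so $r^3N_*\Im(\bar ff')$ is constant. At a zero of $\mathcal W$, this constant is $0$ at infinity and $r_+^3\Im s$ at the horizon.

\emph{Zeros cross from left to right.} Suppose that $\mathcal W(0,\theta_0)=0$. Then $f=f_H$ is real, and $f_\infty=cf$ with $c\in\R\setminus\{0\}$. We differentiate \eqref{radial} in the parameters and use Green's identity. Since $\partial_sf_H\sim yf$ at the horizon, we obtain
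\begin{align*}
\partial_s\mathcal W&=c\Big(r_+^3+8i\theta_0\int N_*^{-1}\Phi_*f^2r^3dr\Big),\\
\partial_\theta\mathcal W&=-c\int\big(32\theta_0N_*^{-1}\Phi_*^2+Cr^{-2}\big)f^2r^3dr .
\end{align*}
The zero is therefore simple, and it moves on a curve $s(\theta)$ with $\Re\frac{ds}{d\theta}(\theta_0)>0$.

\emph{There is at least one crossing.} For $s=0$, the function $f_H$ has a limit at infinity, which is a non-zero multiple of $\mathcal W(0,\theta)$. For $\theta=0$, it is positive and increasing. Suppose that $\mathcal W(0,\theta)\ne0$ for all $\theta<1$. Interior zeros of $f_H$ are simple and its values at both ends do not vanish, so $f_H$ stays positive for all $\theta<1$. A positive solution implies $\mathfrak q_\theta\ge0$. Letting $\theta\to1$ contradicts the hypothesis.

By the argument principle, the number of zeros in $\{\Re s>0\}$ never decreases with $\theta$, and it increases at each crossing. It is therefore positive at $\theta=1$.
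\end{proof}

In the non-rotating frame this mode has the frequency $\Im s+4\Omega\in(0,4\Omega)$, which is the superradiant range.

\begin{lemma}[Small black holes]\label{small}
The last assertion of Theorem \ref{T2} holds.
\end{lemma}
\begin{proof}
By \eqref{ads} with $n=0$ and since $\Omega_0>3/2$, a cut-off $f\in C_c^\infty(0,\infty)$ of the ground state satisfies
\[
\int\Big((1+\rho^2)f_\rho^2+\frac{8f^2}{\rho^2}-\frac{16\Omega_0^2f^2}{1+\rho^2}\Big)\rho^3d\rho<0 .
\]
Let $\rho_+\to0$. On the support of $f$ we have $q\to0$, $G\to1+\rho^2$ and $\Phi_*/\Omega\to1$, uniformly in $q_+\in(0,1+2\rho_+^2)$. Hence $\mathfrak q(f)<0$ if $\Omega\geq\Omega_0$ and $\rho_+$ is small.
\end{proof}

\section{Time-periodic black holes}\label{S4}

We solve \eqref{s1}--\eqref{s5} with
\begin{equation}\label{sbc}
N(r_+)=\Phi(r_+)=0,\qquad k(\infty)=0,\qquad\Phi(\infty)=\Omega,\qquad u,w\in X,
\end{equation}
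where $|\Omega-\Omega_n|\le1$. We allow complex values, in order to use the following consequence of Cauchy's estimates. A holomorphic map from a ball of radius $R$ in a Banach space into the concentric ball of radius $R/8$ is a contraction on the ball of radius $R/2$. The fixed points below depend holomorphically on the parameters, and are real when the parameters are real.

\subsection{Solution to the metric equations}

\begin{lemma}\label{metric}
Suppose that $\delta_1:=r_++\|u\|_X+\|w\|_X$ is small. Then \eqref{s1}--\eqref{s3} and \eqref{sbc} have a unique solution of the form $N=(1+\nu)N_0$, $\Phi=\Omega(1+\beta)\phi_0$ with $|\nu|,|\beta|\le1/4$. It satisfies
\begin{gather*}
|k|\lesssim\delta_1^2\jr^{-6},\qquad|\beta|\lesssim\delta_1,\qquad|\nu|+r\jr^{-2}N_0|\nu'|\lesssim\delta_1^2,\\
|Q(r_+)|\lesssim r_+^4,\qquad |Q-Q(r_+)|\lesssim\delta_1^2\min(1,r)^6 .
\end{gather*}
\end{lemma}
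\begin{proof}
Take continuous functions $\nu,\beta$ bounded by $1/2$, so that $|\Phi/N|\lesssim\jr^{-2}$. We define new functions $\tilde\beta,\tilde\nu$ as follows.

Equation \eqref{s1} gives $|k'|\lesssim\delta_1^2\varpi^2/r$, and hence the bound for $k$. The first equation in \eqref{s2} gives the bound for $Q-Q(r_+)$. We integrate the second one from $r_+$ and obtain
\[
\Omega(1+\tilde\beta)\phi_0=\frac{Q(r_+)}{4r_+^4}\big(1+O(\delta_1)\big)\phi_0+O(\delta_1^2)\phi_0 .
\]
The condition $\tilde\beta(\infty)=0$ determines $Q(r_+)=4\Omega r_+^4(1+O(\delta_1))$, and then $\tilde\beta=O(\delta_1)$. Since $(3r^2N_0)'=12r^3+6r$, equation \eqref{s3} becomes
\begin{equation}\label{nueq}
(3r^2N_0\tilde\nu)'=(e^k-1)(12r^3+6r)+e^k\big(r(U-6)-\tfrac12Q^2e^{4w}r^{-5}\big).
\end{equation}
The right-hand side is $O(\delta_1^2r\jr^{-4})$. Integration from $r_+$ gives the bounds for $\tilde\nu$ and $\tilde\nu'$. The map $(\nu,\beta)\mapsto(\tilde\nu,\tilde\beta)$ is holomorphic with values $O(\delta_1)$, so it is a contraction.
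\end{proof}

\subsection{Solution to the equations for $w$ and $u$}

\begin{lemma}\label{solution}
If $\delta=r_++|\epsilon|$ is small, then \eqref{s1}--\eqref{s5} and \eqref{sbc} have a solution with
\[
u=\epsilon(e_n+f),\qquad\|f\|_X+\|w\|_X+|\Omega-\Omega_n|\lesssim\delta .
\]
It depends continuously on $(r_+,\epsilon)$.
\end{lemma}
\begin{proof}
We insert Lemma \ref{metric} into \eqref{s4}--\eqref{s5} and divide by $1+\nu$. We use the identity
\[
r^{-3}(r^3Nw')'=(1+\nu)r^{-3}(r^3N_0w')'+N_0\nu'w',
\]
its analogue for $u$, and the expansions $U_w=-96w+O(|w|^2+|u|^2)$ and $U_u=-8u+O(|uw|+|u|^3)$. The result is
\begin{equation}\label{red}
Lw=\mathcal N_0+\mathcal N_1,\qquad Lu+16\Omega^2V_0u=\mathcal N_2,
\end{equation}
where the right-hand sides are holomorphic in $(u,w,\Omega)$ and
\[
|\mathcal N_0|\lesssim r_+^8r^{-8},\qquad\|\mathcal N_1\|_Y\lesssim\delta_1^2,\qquad\|\mathcal N_2\|_Y\lesssim\delta_1\|u\|_X .
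\]
In particular $\|\mathcal N_0\|_Y\lesssim r_+$. By Lemma \ref{inverse}, the first equation has a unique solution $w=w(u,\Omega)$ in a fixed small ball, and $\|w\|_X\lesssim r_++\|u\|_X^2$.

Now set $u=\epsilon(e_n+f)$ with $(f|e_n)=0$, and $16\Omega^2=16\Omega_n^2+\tau$. After division by $\epsilon$, the second equation is \eqref{border} with
\[
F=\epsilon^{-1}\mathcal N_2-(Le_n+16\Omega_n^2V_0e_n)-\tau V_0f .
\]
This is holomorphic, also at $\epsilon=0$, and $\|F\|_Y\lesssim\delta+|\tau|\,\|f\|_X$. Lemma \ref{nondeg} gives a contraction in $(f,\tau)$ on a fixed small ball, whose fixed point is $O(\delta)$.

In the variable $r/r_+$, the spaces do not depend on $r_+$, up to locally uniform equivalence of norms, and all the contractions depend continuously on $r_+$. This gives the continuity.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
\emph{Regularity.} The function $N$ has a simple zero at $r_+$ and is positive for $r>r_+$. Suppose that $u,w,N,\Phi\in C^{j+1}[r_+,\infty)$, which holds for $j=0$. Then $\Phi/N\in C^j$, so $k,Q\in C^{j+1}$ and $N,\Phi\in C^{j+2}$. The right-hand sides of \eqref{s4}--\eqref{s5} are then $C^{j+1}$. Integrating from $r_+$ and dividing by $r^3N$ gives $u',w'\in C^{j+1}$. Hence all the functions are smooth up to $r_+$.

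The metric $h$ therefore extends smoothly in Kruskal coordinates. So does $\A=(\Phi/N)\,N\,dt$. By \eqref{nueq}, $r^2(N-1-r^2)$ has a limit at infinity, so Lemma \ref{infinity} applies after the change \eqref{change}. This proves \eqref{eve} and (1).

\emph{Periodicity.} We pass to the non-rotating frame by \eqref{gauge} with $\chi=-\Omega t$. Then $\psi=e^{4i\Omega t}\tanh(u/2)$, and the other fields do not depend on $t$. This proves (2).

\emph{Non-stationarity.} Let $\epsilon\neq0$, and suppose that a Killing field is timelike for $r>R$. Its average over $\mathcal G$ is again a Killing field, timelike for $r>R$. Being invariant, it has the form
\[
\xi=\xi^t\partial_t+\xi^r\partial_r+\xi^3Z
\]
in the co-rotating gauge, with coefficients depending on $(t,r)$. Its flow permutes the orbits isometrically, so $\xi^r=0$. It descends to a Killing field of $h$, so $\xi^t$ is constant. Thus $\xi^3Z$ is a Killing field tangent to the orbits. But $Z$ does not preserve the metric of an orbit on which $u\ne0$. The zeros of $u$ in $(r_+,\infty)$ are isolated, by \eqref{s5}, so $\xi^3=0$. Finally $g(\partial_t,\partial_t)\sim(\Omega^2-1)r^2$ is positive for large $r$. This is a contradiction.

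If $\epsilon=0$, consider the solution \eqref{MP} with the same $r_+$ and $\Omega$. It has $q_+=O(r_+^2)$, so its $\|w\|_X$, $\nu$ and $\beta$ are $O(r_+)$. It coincides with our solution by the uniqueness of the small fixed points. This proves (3).

\emph{The charges.} Equation \eqref{s2} and the normalization in \eqref{modes} give
\[
Q_\infty=16\Omega_n\epsilon^2+O(\delta^3).
\]
For the mass, we integrate \eqref{nueq} over $(r_+,\infty)$. We integrate its first term by parts and use \eqref{s1}. Since $\int Q^2r^{-5}dr=O(\delta^4)$, we find
\begin{align*}
3\mu=3r_+^2&+6\int\big(N_0w'^2+8r^{-2}w^2\big)r^3dr\\
&+\frac12\int\big(N_0u'^2+8r^{-2}u^2+16\Omega^2V_0u^2\big)r^3dr+O(\delta^3).
\end{align*}
By \eqref{red}, the first integral equals $-\int w(\mathcal N_0+\mathcal N_1)r^3dr$, which is $O(\delta^3)$. The second equals $32\Omega^2\int V_0u^2r^3dr+O(\delta^3)$. Hence
\[
3\mu=3r_+^2+16\Omega_n^2\epsilon^2+O(\delta^3),
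\]
and (4) follows. \qed

\begin{proof}[Proof of Corollary \ref{C1}]
Restrict to $\epsilon>0$. The map $(r_+^2,\epsilon^2)\mapsto(E,J)$ is continuous, and it differs from an invertible linear map $\Lambda$ by $O((r_+^2+\epsilon^2)^{3/2})$. Since $0<j<1/\Omega_n$, the point $\Lambda^{-1}(E,jE)$ is the centre of a disc of radius $cE$ inside the open positive quadrant, with $c$ independent of $E$. For small $E$, Brouwer's theorem gives a preimage of $(E,jE)$ in this disc.
\end{proof}

\section{The non-linear instability}\label{S5}

We put $g_*$ in the ingoing gauge by \eqref{change}. Its coefficients are analytic at $r_+$. Let $s_0$ be given by Proposition \ref{growing}. Using \eqref{gauge} with $\chi$ linear in $v$, we add the constant $\frac14\Im s_0$ to $\Phi_*$. The growing mode then takes the form $e^{v\Re s_0}f(r)$, where $f$ is analytic at $r_+$ and $O(r^{-4})$. From now on $\mu$, $Q_\infty$ and $\Phi_\infty$ have their background values.

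The unknown is $f=(w-w_*,\Re\psi,\Im\psi)$. It determines $k,Q,\Phi,N$, in this order, through \eqref{hyp} and \eqref{bc}. We write the remaining equations \eqref{wave} as $\mathcal F(f)=0$.

\subsection{Function spaces}
Let $\Delta$ be a closed disc in $\mathbb C$ centred at $r_+$. We take it so small that the background is holomorphic near $\Delta$ and
\begin{equation}\label{disc}
\Re\frac{r-r_+}{N_*(r)}\ge c>0\qquad\text{on }\Delta .
\end{equation}
All functions below are continuous on $\Gamma=\Delta\cup[r_+,\infty)$, holomorphic in the interior of $\Delta$ and real on the real axis. For $s>0$, let $Y_s$ and $X_s$ be the spaces of such functions, of class $C^0$ and $C^2$ respectively, with norms
\begin{gather*}
\|F\|_{Y_s}=\sup_\Gamma\frac{|r|^3|F|}{1+s/|r|},\qquad\|f\|_{X_s}=|f|_3+\|r^2f''\|_{Y_s},\\
\text{where}\quad |f|_p=\sup_\Gamma|r|^p\big(|f|+|rf'|\big).
\end{gather*}
Different values of $s$ give equivalent norms.

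The linearization of $\mathcal F$ at zero maps $e^{sv}f(r)$ to $e^{sv}(B_s+\mathcal K)f$, where
\[
B_sf=2sf'+3sr^{-1}f+r^{-3}(r^3N_*f')' .
\]
The operator $\mathcal K$ does not depend on $s$. It consists of first-order terms, and of integrals from $r$ to $\infty$ which come from \eqref{hyp}. Inspecting \eqref{hyp}--\eqref{wave}, with $w_*=O(r^{-4})$, we see that
\begin{equation}\label{K}
|\mathcal Kf|\lesssim|r|^{-p-1}|f|_p,\qquad 2\le p\le4 .
\end{equation}
For large real $r$, only the values of $f$ on $[r,\infty)$ enter this bound.

\subsection{Estimates without loss of derivatives}

\begin{lemma}\label{resolvent}
For every $s>0$, the operator $B_s+\mathcal K:X_s\to Y_s$ is Fredholm of index zero. For large $s$ it is invertible, and its inverse is bounded uniformly in $s$.
\end{lemma}
\begin{proof}
We first invert $B_s$ for large $s$. Let $\|F\|_{Y_s}\le1$.

\emph{The bound for $f$ on the real axis.} Since $N_*=r^2+1+O(r^{-2})$, we have
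\[
r^pB_sr^{-p}=-(2p-3)s/r-p(4-p)+O(r^{-2}).
\]
For $p=2,3$ and large $s$, this is at most $-c(1+s/r)$. The case $p=2$ shows that $B_s$ obeys the maximum principle for the function $r^2f$. No boundary condition is needed at $r_+$, because $N_*(r_+)=0$ and the coefficient of $f'$ is positive there.

The exponents of $B_s$ at $r_+$ are $0$ and $-2s/N_*'(r_+)<0$. Hence $B_sf=F$ has a one-parameter family of solutions holomorphic in $\Delta$. By the maximum principle, for every $R$ exactly one of them vanishes at $r=R$. The barrier $r^{-3}$ bounds it by $Cr^{-3}$ on $[r_+,R]$. Letting $R\to\infty$, we obtain a solution with $|f|\lesssim r^{-3}$ on $[r_+,\infty)$. It is the only solution in $X_s$.

\emph{The bound for $f'$ on the real axis.} The function $P=r^3N_*f'$ satisfies
\begin{equation}\label{P}
P'+2sP/N_*=r^3F-3sr^2f,\qquad P(r_+)=0 .
\end{equation}
The right-hand side is $O(1+s/r)$. Replacing $P$ by $N_*/r$ in the left-hand side gives $1+2s/r+O(r^{-2})\geq c(1+s/r)$. By comparison $|P|\lesssim N_*/r$, that is, $|f'|\lesssim r^{-4}$.

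\emph{The bounds in the disc.} Along a radius $r=r_++\ell e^{i\vartheta}$, equations \eqref{disc} and \eqref{P} give
\[
\frac{d|P|}{d\ell}\le-\frac{2cs}{\ell}|P|+Cs(1+|f|).
\]
Therefore $|P|\lesssim\ell\,(1+\sup|f|)$, and so $|f'|\lesssim1+\sup|f|$. The suprema are taken over the segment from $r_+$ to $r$. By Gr\"onwall's lemma, $f$ and $f'$ are bounded in $\Delta$, uniformly in $s$.

\emph{The bound for $f''$.} The equation now gives $|N_*f''|\lesssim(1+s/|r|)|r|^{-3}$ on $\Gamma$. Outside the interior of $\Delta$ we have $|N_*|\gtrsim|r|^2$, which yields the required bound there. In particular $|f''|\lesssim s$ on the circle $\partial\Delta$. By the maximum modulus principle, the same bound holds in all of $\Delta$. Thus $\|f\|_{X_s}\lesssim1$.

By \eqref{K} with $p=3$, we have $\|\mathcal Kf\|_{Y_s}\lesssim s^{-1}\|f\|_{X_s}$. Hence $B_s+\mathcal K$ is uniformly invertible for large $s$. Finally, for any $s$ and $s_1$, the operator $B_s+\mathcal K-B_{s_1}$ is bounded from the norm $|\cdot|_2$ to $Y_s$. By the Arzel\`a--Ascoli theorem it is compact on $X_s$. Taking $s_1$ large gives the Fredholm property.
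\end{proof}

Let $\Sigma$ be the set of $s>0$ for which $B_s+\mathcal K$ has a non-trivial kernel in $X_s$. The field $\psi$ enters \eqref{hyp} and the equation for $w$ only quadratically. The growing mode therefore gives an element of this kernel, and $\Re s_0\in\Sigma$. By Lemma \ref{resolvent}, $\Sigma$ is bounded. We fix
\[
\lambda\in\Sigma\quad\text{with}\quad2\lambda>\sup\Sigma,
\]
and an element $f_1\neq0$ of the kernel of $B_\lambda+\mathcal K$. Then
\begin{equation}\label{nonres}
\sup_{n\ge2}\big\|(B_{n\lambda}+\mathcal K)^{-1}\big\|_{Y_{n\lambda}\to X_{n\lambda}}<\infty .
\end{equation}

\begin{lemma}[The mode is visible at infinity]\label{visible}
The limit of $r^4f_1$ as $r\to\infty$ exists and is not zero.
\end{lemma}
\begin{proof}
As in Lemma \ref{infinity}, using the equation twice shows that $r^3N_*f_1'$ and $r^4f_1$ have limits. They vanish simultaneously. Let $M(r)$ be the supremum of $r^4(|f_1|+r|f_1'|)$ over $[r,\infty)$. By \eqref{K} with $p=4$, we have $|(r^3N_*f_1')'|\lesssim r^{-2}M(r)$.

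If the limits vanish, two integrations from infinity give $M(r)\lesssim M(r)/r$. Then $f_1$ vanishes for large $r$, and so do the linearized $k,Q,\Phi,N$. Together these functions solve a linear system of ordinary differential equations which is regular on $(r_+,\infty)$. Hence $f_1=0$, a contradiction.
\end{proof}

\subsection{Convergence of the series}
Set $z=e^{\lambda v}$, so that $\partial_v=\lambda z\partial_z$. Let $\mathcal X$ and $\mathcal Y$ be the spaces of series $\sum_{n\ge1}z^nf_n(r)$ with the norms $\sum\|f_n\|_{X_{n\lambda}}$ and $\sum\|f_n\|_{Y_{n\lambda}}$.

\begin{lemma}\label{analytic}
The map $\mathcal F$ is analytic from a neighbourhood of zero in $\mathcal X$ to $\mathcal Y$.
\end{lemma}
\begin{proof}
Let $\mathfrak A$ be the Banach algebra of series $\sum_{n\ge0}z^na_n(r)$ with the norm $\sum\sup_\Gamma|a_n|$. The norm of $Y_s$ decreases as $s$ increases, so multiplication is bounded from $\mathfrak A\times\mathcal Y$ to $\mathcal Y$.

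For $f\in\mathcal X$, the series $r^3w$, $r^4w'$, $r^3\psi$ and $r^4\psi'$ belong to $\mathfrak A$. We integrate \eqref{hyp} from infinity, with the constants \eqref{bc}. The integrands for $k$, $Q$, $\Phi$ and $r^2(N-1-r^2)$ lie in $r^{-7}\mathfrak A$, $r^{-4}\mathfrak A$, $r^{-5}\mathfrak A$ and $r^{-3}\mathfrak A$ respectively. Hence
\[
r^6k,\qquad Q,\qquad\Phi,\qquad r^5\Phi',\qquad r^{-2}N,\qquad r^{-1}N'
\]
are analytic functions of $f$ with values in $\mathfrak A$.

By the definition of the norms, the five linear maps
\[
f\longmapsto f,\quad rf',\quad r^{-1}f_v,\quad f_v',\quad r^2f''
\]
are bounded from $\mathcal X$ to $\mathcal Y$. Subtract the background equations from \eqref{wave}. Every remaining term is of one of two kinds. It may be one of these five expressions, multiplied by an analytic function of $f$ with values in $\mathfrak A$. For instance, $N\psi''=(r^{-2}N)(r^2\psi'')$ and $\bar\psi\psi'\psi_v=\bar\psi\,(r\psi')(r^{-1}\psi_v)$. Otherwise it is an $O(r^{-4})$ background function, multiplied by such an analytic function whose coefficient of $z^0$ vanishes. Terms of both kinds are analytic with values in $\mathcal Y$.
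\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $\mathcal X_2\subset\mathcal X$ and $\mathcal Y_2\subset\mathcal Y$ consist of the series which start at $n=2$. For $a\in\R$ and $\tilde f\in\mathcal X_2$, the coefficient of $z$ in $\mathcal F(azf_1+\tilde f)$ is $a(B_\lambda+\mathcal K)f_1=0$. Hence
\[
(a,\tilde f)\longmapsto\mathcal F(azf_1+\tilde f)
\]
takes values in $\mathcal Y_2$. Its derivative in $\tilde f$ at the origin acts on the $n$-th coefficient by $B_{n\lambda}+\mathcal K$. By \eqref{nonres}, this derivative is invertible. The implicit function theorem gives, for a small $a>0$, an exact solution
\[
f=azf_1+\sum_{n\geq2}z^nf_n\in\mathcal X .
\]

This solution is holomorphic in $|z|<1$, so $f$, $rf'$ and all their $v$-derivatives are $O(r^{-3})$ for $v<0$. It is holomorphic in $r$ near $r_+$. For the remaining real $r>r_+$ we have $N>0$ when $|z|$ is small, and \eqref{hyp}--\eqref{wave} give smoothness in $r$ by induction. Fix a real $r_1<r_+$ in the interior of $\Delta$. By Lemma \ref{infinity}, the metric $g$ solves \eqref{eve} for $r\geq r_1$ and small $z>0$, with the conformal boundary and the charges of $g_*$. Since $N_*(r_1)<0$, the hypersurface $\{r=r_1\}$ is spacelike for small $z$. This proves (1).

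The regularity argument of Lemma \ref{infinity} applies unchanged to complex $z$. Thus $r^{-2}g$ and $r^4f$ are smooth up to $r=\infty$ and holomorphic in $z$ near $0$. At $z=0$ they take their background values, which proves (2). In particular
\[
\Pi(v)-\Pi_*=a\,e^{\lambda v}\lim_{r\to\infty}r^4f_1+O(e^{2\lambda v}).
\]
By Lemma \ref{visible}, this proves (3) for $v$ sufficiently negative. A translation in $v$ makes all the statements valid for $v\le0$. The last assertion of the theorem is Lemma \ref{small}. \qed

\begin{thebibliography}{99}
\bibitem{AS} S. Alexakis, V. Schlue, Non-existence of time-periodic vacuum space-times, J. Differential Geom. 108 (2018).
\bibitem{BP} D. Bambusi, S. Paleari, Families of periodic solutions of resonant PDEs, J. Nonlinear Sci. 11 (2001).
\bibitem{Basu} P. Basu, J. Bhattacharya, S. Bhattacharyya, R. Loganayagam, S. Minwalla, V. Umesh, Small hairy black holes in global AdS spacetime, JHEP 10 (2010), 045.
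\bibitem{Besse} A. Besse, Einstein manifolds, Springer, 1987.
\bibitem{BR} P. Bizo\'n, A. Rostworowski, On weakly turbulent instability of anti-de Sitter space, Phys. Rev. Lett. 107 (2011), 031102.
\bibitem{BBM} H. Bondi, M. van der Burg, A. Metzner, Gravitational waves in general relativity VII, Proc. Roy. Soc. London A 269 (1962).
\bibitem{CFL} X. Cabr\'e, E. Fontich, R. de la Llave, The parameterization method for invariant manifolds I, Indiana Univ. Math. J. 52 (2003).
\bibitem{CS1} A. Chatzikaleas, J. Smulevici, Non-linear periodic waves on the Einstein cylinder, arXiv:2201.05447.
\bibitem{CS2} A. Chatzikaleas, J. Smulevici, Time periodic solutions and Nekhoroshev stability to non-linear massive Klein--Gordon equations in Anti-de Sitter, arXiv:2304.12784.
\bibitem{CL} P. Chesler, D. Lowe, Nonlinear evolution of the AdS$_4$ superradiant instability, Phys. Rev. Lett. 122 (2019), 181101.
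\bibitem{CSR} O. Chodosh, Y. Shlapentokh-Rothman, Time-periodic Einstein--Klein--Gordon bifurcations of Kerr, Comm. Math. Phys. 356 (2017).
\bibitem{Chr} P. Chru\'sciel, On periodic solutions of nonlinear wave equations, including Einstein equations with a negative cosmological constant, arXiv:1711.11261.
\bibitem{DHS} \'O. Dias, G. Horowitz, J. Santos, Black holes with only one Killing field, JHEP 07 (2011), 115.
\bibitem{DSW} \'O. Dias, J. Santos, B. Way, Black holes with a single Killing vector field: black resonators, JHEP 12 (2015), 171.
\bibitem{Dold} D. Dold, Unstable mode solutions to the Klein--Gordon equation in Kerr-anti-de Sitter spacetimes, Comm. Math. Phys. 350 (2017).
\bibitem{GHIW} S. Green, S. Hollands, A. Ishibashi, R. Wald, Superradiant instabilities of asymptotically anti-de Sitter black holes, Class. Quantum Grav. 33 (2016), 125022.
\bibitem{HHT} S. Hawking, C. Hunter, M. Taylor-Robinson, Rotation and the AdS/CFT correspondence, Phys. Rev. D 59 (1999), 064005.
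\bibitem{HR} S. Hawking, H. Reall, Charged and rotating AdS black holes and their CFT duals, Phys. Rev. D 61 (2000), 024014.
\bibitem{IM} T. Ishii, K. Murata, Black resonators and geons in AdS$_5$, Class. Quantum Grav. 36 (2019), 125011.
\bibitem{IMSW} T. Ishii, K. Murata, J. Santos, B. Way, Superradiant instability of black resonators and geons, JHEP 07 (2020), 206.
\bibitem{KM} C. Kehle, G. Moschidis, Weakly turbulent dynamics on Schwarzschild--AdS black hole spacetimes, arXiv:2604.12118.
\bibitem{KLR} H. Kunduri, J. Lucietti, H. Reall, Gravitational perturbations of higher dimensional rotating black holes: tensor perturbations, Phys. Rev. D 74 (2006), 084021.
\bibitem{MR} M. Maliborski, A. Rostworowski, Time-periodic solutions in an Einstein AdS--massless-scalar-field system, Phys. Rev. Lett. 111 (2013), 051102.
\bibitem{Mos} G. Moschidis, A proof of the instability of AdS for the Einstein--massless Vlasov system, Invent. Math. 231 (2023).
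\bibitem{Mur} K. Murata, Instabilities of Kerr-AdS$_5\times S^5$ spacetime, Prog. Theor. Phys. 121 (2009).
\bibitem{Pal} R. Palais, The principle of symmetric criticality, Comm. Math. Phys. 69 (1979).
\bibitem{SR} Y. Shlapentokh-Rothman, Exponentially growing finite energy solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes, Comm. Math. Phys. 329 (2014).
\end{thebibliography}

\end{document}
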